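# Exponential chaos and exponential ultrametricity in Ising mean-field spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that chaos in temperature and ultrametricity hold up to exponentially small probability in the Sherrington–Kirkpatrick (SK) model and in every Ising mixed $p$-spin model. The results hold at all positive temperatures and all constant external fields, with no perturbation of the Hamiltonian. Thus violating either property costs an extensive amount of free energy. The chaos theorem also covers changes of field and disorder: the overlap between two systems concentrates exponentially unless their Hamiltonians agree up to a global spin flip.

## 1. Introduction

Bolthausen and Kistler [5] studied a random energy model with an extensive cavity field, as a solvable example of ultrametricity and chaos in temperature. Their chaos estimate is exponential in the system size and comes from the empirical law of the cavity fields. We prove exponential forms of both properties for the SK model and its mixed $p$-spin generalizations.

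### 1.1 Results

Let $\Sigma_N=\{\pm1\}^N$ and $R(\sigma,\sigma')=\sigma\cdot\sigma'/N$. A *family* of $n$ systems consists of Hamiltonians

$$H^a_N(\sigma)=\sum_{p\ge2}N^{-(p-1)/2}\sum_{i_1,\dots,i_p\le N}g^a_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p}+h_a\sum_{i\le N}\sigma_i,\qquad a\le n .$$

Here $h\in\mathbb R^n$, and the vectors $(g^a_{i_1\dots i_p})_{a\le n}$ are independent centered Gaussian vectors with covariance matrices $C_p$, possibly singular. We assume $0<\sum_p2^pC_p^{aa}<\infty$ for each $a$. Then

$$\operatorname{Cov}\big(H^a_N(\sigma),H^b_N(\sigma')\big)=N\xi_{ab}(R(\sigma,\sigma')),\qquad \xi_{ab}(r)=\sum_pC_p^{ab}r^p .$$

Temperatures are absorbed into the Hamiltonians, so the Gibbs measures are $G^a_N=e^{H^a_N}/Z^a_N$.

Call systems $a,b$ *twins with sign* $\varsigma\in\{\pm1\}$ if $h_b=\varsigma h_a$ and $g^b_{i_1\dots i_p}=\varsigma^pg^a_{i_1\dots i_p}$ almost surely for all $p$. This says that $H^b_N(\sigma)=H^a_N(\varsigma\sigma)$.

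**Theorem 1 (chaos).** *Suppose systems 1 and 2 are not twins. Let $\chi_{12}$ be the constant of Lemma 3 below, which is $0$ if $h_1h_2=0$. For every $\delta>0$ there is $K$ such that, for all $N$,*

$$\mathbb E\,G^1_N\otimes G^2_N\big(|R(\sigma^1,\sigma^2)-\chi_{12}|\ge\delta\big)\le Ke^{-N/K}.$$

This applies to one Hamiltonian at any two distinct temperatures. It also applies to two fields with $|h_1|\ne|h_2|$, and to partially resampled disorder.

Call a single system *symmetric* if its field is zero and it has only even interactions. Write $R_{ab}=R(\sigma^a,\sigma^b)$, and let $\underline q$ be the smallest point in the support of its Parisi measure.

**Theorem 2 (ultrametricity).** *For every system and every $\delta>0$ there is $K$ such that the following event has $\mathbb EG_N^{\otimes3}$-probability at most $Ke^{-N/K}$ for all $N$.*

- *If the system is not symmetric:* $R_{12}\le\min(R_{13},R_{23})-\delta$ *or* $R_{12}\le\underline q-\delta$.
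- *If it is symmetric:* $|R_{12}|\le\min(|R_{13}|,|R_{23}|)-\delta$ *or* $R_{12}R_{13}R_{23}\le-\delta$.

By Jensen's inequality, constraining the replicas to any of these events lowers their total free energy per site by at least $1/K$ in the limit. The proof is by compactness and gives no explicit value of $K$.

### 1.2 Previous work

An extensive cost was predicted by Franz, Parisi and Virasoro [12] for violations of ultrametricity, and by Rizzo and Crisanti [22] for temperature chaos in the SK model. Talagrand [25], [26, §15.7] proposed to prove both properties through the free energy of constrained replicas. Panchenko [19] showed that Talagrand's variational bound for this free energy is sharp for even mixtures, but this does not give the required strict inequality.

The strongest previous results on ultrametricity and temperature chaos show that the relevant probabilities tend to zero, without a rate.

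- Panchenko proved ultrametricity under the Ghirlanda–Guerra identities [14], hence for generic or perturbed models. He proved temperature chaos for generic even mixtures [17], following work of Chen and Panchenko [11] and Chen [9]. The SK model and the pure $p$-spin models are not generic.
- Aronow and Lopatto [2] recently identified the limiting overlap array, and so proved ultrametricity, for all unperturbed even mixtures. They also proved temperature chaos for the SK model at zero field, and for zero-field even mixtures under a condition on the two Parisi measures.

Disorder chaos was first proved by Chatterjee [7]. Chen obtained exponential bounds for it for even mixtures and under convexity assumptions [8, 10].

The main novelty of Theorems 1 and 2 is the exponential bound, already for the zero-field SK model. The qualitative statements also go beyond these works. Examples are temperature chaos for the SK model in a field and for all pure $p$-spin models, and ultrametricity for all unperturbed models with odd interactions.

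Ising spins are essential. Pure spherical models with $p\ge3$ have no temperature chaos at low temperature [23], and in the spherical SK model ultrametricity is not seen at the level of the free energy [20].

### 1.3 Idea of the proof

Conditionally on sampled configurations, the disorder is more log-concave than a Gaussian, because $\log Z$ is convex in the disorder. This constrains the empirical law of the local fields on every event that is not exponentially unlikely (Section 3).

Synchronization [18, 19] and the cavity method [1] describe such an event by a vector-valued Parisi diffusion (Section 4). If two coordinates of this diffusion are partially correlated, one contributes a log-*convex* factor to the law of the other. Since $(\log\cosh)''(z)\asymp e^{-2|z|}$, we can make that factor dominate by moving into the tails, and this contradicts log-concavity (Section 5). The Parisi formula then identifies the bottom of the hierarchy (Section 6).

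Large exponential tilts of cavity fields are also used in [2] to separate overlap levels.

## 2. Preliminaries

For a matrix $Q$, let $\xi'(Q)$ have entries $\xi'_{ab}(Q_{ab})$. By the Schur product theorem, this map preserves positive semidefinite matrices and their order. Put $\theta_{ab}(r)=r\xi'_{ab}(r)-\xi_{ab}(r)$ and $\vartheta(Q)=\sum_{a,b}\theta_{ab}(Q_{ab})$. For $q,q'>0$ and $|r|\le\sqrt{qq'}$, the Cauchy–Schwarz inequality gives

$$|\xi'_{ab}(r)|\le\frac{|r|}{\sqrt{qq'}}\sqrt{\xi'_{aa}(q)\xi'_{bb}(q')},\qquad|\xi''_{ab}(r)|\le\sqrt{\xi''_{aa}(q)\xi''_{bb}(q')}.\tag{1}$$

The constant $K$ may change from line to line, and $\asymp$ means equality up to bounded positive factors.

### 2.1 Parisi diffusions

Let $A$ be a Lipschitz nondecreasing path of symmetric $n\times n$ matrices on $[0,1]$ with $A(0)=0$. Let $x\ge0$ be right-continuous and of bounded variation. Let $B$ be a continuous centered Gaussian martingale with $\operatorname{Cov}B_t=A(t)$. Define

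$$\partial_t\Phi+\tfrac12\operatorname{tr}(\dot A\nabla^2\Phi)+\tfrac x2\nabla\Phi^T\dot A\nabla\Phi=0,\qquad\Phi(1,z)=\sum_a\log2\cosh z_a,\tag{2}$$

$$dX_t=x(t)\dot A(t)M_t\,dt+dB_t,\qquad M_t=\nabla\Phi(t,X_t),\qquad X_0=h.\tag{3}$$

As usual (see [3]), $\Phi$ is constructed by the Cole–Hopf formula for step functions $x$, and by $L^1$ approximation in general. The construction needs neither monotonicity of $x$ nor invertibility of $\dot A$. The function $\Phi(t,\cdot)$ is even, and its derivatives of each positive order are bounded.

By Itô's formula, $M$ is a martingale with $dM=\nabla^2\Phi\,dB$ and $M^a_1=\tanh X^a_1$, and

$$\Phi(0,h)=\mathbb E\Phi(1,X_1)-\tfrac12\mathbb E\int_0^1xM^T\dot AM\,dt.\tag{4}$$

Write $\mathbb E_{s,z}$ for the diffusion started at $X_s=z$, and put $Z_t=z+B_t-B_s$. By Girsanov's theorem and (2), the law of $(X_t)_{s\le t\le r}$ has density $\exp\int_s^rx(t)\,d\Phi(t,Z_t)$ with respect to that of $Z$. After integration by parts, this density is

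$$\exp\Big\{x(r-)\Phi(r,Z_r)-x(s)\Phi(s,z)-\int_{(s,r)}\Phi(t,Z_t)\,dx(t)\Big\}.\tag{5}$$

In particular, the support of $X_t$ in (3) is $h+\operatorname{Ran}A(t)$.

Uniformly in $t$ and $z,w\in\mathbb R^n$, we have

$$|\operatorname{artanh}\partial_a\Phi(t,z)-z_a|\le K,\qquad w^T\nabla^2\Phi(t,z)w\asymp\sum_aw_a^2e^{-2|z_a|}.\tag{6}$$

Indeed, under $\mathbb E_{t,z}$ the vector $X_1-z$ is a Gaussian plus a bounded term. Hence $1\mp\partial_a\Phi=\mathbb E_{t,z}[1\mp\tanh X^a_1]\asymp\min(1,e^{\mp2z_a})$, which gives the first bound. For the second, Itô's formula gives

$$\nabla^2\Phi(t,z)=\mathbb E_{t,z}\operatorname{diag}(\cosh^{-2}X_1^a)+\mathbb E_{t,z}\int_t^1x\,\nabla^2\Phi\,\dot A\,\nabla^2\Phi\,dt' .$$

The first term is comparable to $\operatorname{diag}(e^{-2|z_a|})$. The second lies between $0$ and $\|x\|_\infty\operatorname{Cov}_{t,z}M_1\le n\|x\|_\infty\operatorname{diag}(1-(\partial_a\Phi)^2)$. This proves (6).

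**Branching copies.** Let $T$ be a symmetric $k\times k$ array in $[0,1]$ with unit diagonal and $T_{\ell\ell'}\ge\min(T_{\ell\ell''},T_{\ell'\ell''})$. Take jointly Gaussian $B^1,\dots,B^k$ with $\mathbb EB^\ell_t(B^{\ell'}_{t'})^T=A(t\wedge t'\wedge T_{\ell\ell'})$, and solve (3) with each of them. Given the solutions $X^\ell$, sample independent spins $\varepsilon^\ell_a\in\{\pm1\}$ with means $\tanh X^{\ell,a}_1$.

Let $\Pi_T$ be the law of $(\varepsilon^\ell,X^\ell_1)_{\ell\le k}$. It is jointly continuous in $T$ and $x\in L^1$, for uniformly bounded $x$. Write $\Pi_{k,s}$ when all off-diagonal entries of $T$ equal $s$.

### 2.2 The Parisi measure and the constant $\chi_{ab}$

For a probability measure $m$ on $[0,1]$, let $\phi_{a,m}$ solve (2) with $n=1$, $A=\xi'_{aa}$ and $x(q)=m([0,q])$. Set

$$\mathcal P_a(m)=\phi_{a,m}(0,h_a)-\tfrac12\int(\theta_{aa}(1)-\theta_{aa}(q))\,m(dq).$$

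The Parisi formula [24, 16] states that $N^{-1}\mathbb E\log Z^a_N\to\min\mathcal P_a$. The minimizer $\mu_a$, called the Parisi measure, is unique [3].

Let $\underline q_a=\min\operatorname{supp}\mu_a$ and $f_a(y)=\partial_z\phi_{a,\mu_a}(\underline q_a,h_a+y)$. For $Y_a\sim N(0,\xi'_{aa}(\underline q_a))$, the optimality conditions [10, Proposition 1] at $\underline q_a$ read

$$\mathbb Ef_a(Y_a)^2=\underline q_a,\qquad\xi''_{aa}(\underline q_a)\,\mathbb Ef_a'(Y_a)^2\le1.\tag{7}$$

The following fixed-point argument is due to Chen [8, 9].

**Lemma 3.** *For $|r|\le(\underline q_a\underline q_b)^{1/2}$, let $\psi(r)=\mathbb Ef_a(Y_a)f_b(Y_b)$, where $(Y_a,Y_b)$ is Gaussian with the marginals above and covariance $\xi'_{ab}(r)$. Then $\psi$ has a unique fixed point $\chi_{ab}$. It equals $\underline q_a$ if the two systems are identical, and it is $0$ if $h_ah_b=0$.*

*Proof.* By (7), $\psi$ maps its interval of definition into itself. In the interior, $\psi'(r)=\xi''_{ab}(r)\,\mathbb Ef_a'(Y_a)f_b'(Y_b)$, and $(Y_a,Y_b)$ is nondegenerate by (1). The functions $f_a',f_b'$ are positive and nonconstant, so the Cauchy–Schwarz inequality is strict. By (1) and (7), $|\psi'|<1$. This gives existence and uniqueness.

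For identical systems, $\underline q_a$ is a fixed point by (7). If $h_a=0$, then $f_a$ is odd, so $0$ is also a fixed point for the pair $(a,a)$. Hence $\underline q_a=0$, and $\chi_{ab}=0$ for every $b$. ∎

### 2.3 Standard tools

For $\boldsymbol\sigma,\boldsymbol\sigma'\in\Sigma_N^n$, let $R(\boldsymbol\sigma,\boldsymbol\sigma')$ be the matrix $(R(\sigma^a,\sigma'^b))_{a,b}$.

**(T1) Gaussian interpolation.** Suppose two Gaussian Hamiltonians on a finite set have the same mean, and their covariances differ by at most $\eta$. Then their expected log-partition functions differ by at most $\eta$. For a nonnegative function $f$ of $k$ replicas, the two values of $\mathbb E\langle f\rangle$ differ by a factor at most $e^{K_k\eta}$. Both facts follow by differentiating along the usual interpolation.

**(T2) Synchronization.** Enumerate as $\kappa_1,\kappa_2,\dots$ the functions $R\mapsto\prod_{i\le m}v_i^TR^{\circ p}v_i$, where $m,p\ge1$, $v_i\in\mathbb Q^n$, and $\circ$ denotes the entrywise power. Rescale each one to be bounded by 1 and 1-Lipschitz on $[-1,1]^{n\times n}$. Each $\kappa_j(R(\cdot,\cdot))$ is a covariance on $\Sigma_N^n$.

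Let $(R^{\ell\ell'})$ be a limit in law of the overlap matrices of replicas drawn from random measures $\hat\nu_N$ on $\Sigma_N^n$. Suppose that $R^{\ell\ell}=S$ is deterministic, and that

$$k\,\mathbb E[f\kappa_j(R^{1,k+1})]=\mathbb Ef\;\mathbb E\kappa_j(R^{12})+\sum_{\ell=2}^k\mathbb E[f\kappa_j(R^{1\ell})]\tag{8}$$

for all $j,k$ and all continuous functions $f$ of the overlaps of the first $k$ replicas.

Put $T_{\ell\ell'}=\operatorname{tr}R^{\ell\ell'}/n$. Panchenko's synchronization theorem [18, §6], [19] states that $R^{\ell\ell'}=Q(T_{\ell\ell'})$ for a deterministic, Lipschitz, nondecreasing function $Q$ with positive semidefinite values. The array $T$ satisfies the scalar Ghirlanda–Guerra identities. It is therefore nonnegative and ultrametric, and it is the overlap array of a Ruelle cascade [14], [15, Chapter 2].

Let $\zeta$ be the law of $T_{12}$ and $\mathcal T=\operatorname{supp}\zeta$. For $s\in\mathcal T$, the $k\times k$ array with all off-diagonal entries equal to $s$ lies in the support of the law of $T$, because cascades branch infinitely at every level.

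Set $Q(0)=0$ and $Q(1)=S$. Monotonicity is preserved, since the Gram matrix of two replicas gives $Q(t)\le S$. The *diffusion of $(\zeta,Q)$* is (2)–(3) with

$$x(t)=\zeta([0,t]),\qquad A(t)=\xi'(Q(t))\ \text{ for }t\in\mathcal T\cup\{0,1\},$$

and with $A$ affine on each gap of $\mathcal T\cup\{0,1\}$.

**(T3) Cavity fields on a cascade.** In the setting of (T2), let $Y_1,Y_2$ be $\mathbb R^n$-valued Gaussian fields on $\Sigma_N^n$ with mean $h$ and covariance $\xi'(R)+o(1)$. Let $\Theta$ be a centered real Gaussian field with covariance $2\vartheta(R)$. Take all three independent of each other and of $\hat\nu_N$. Then

$$\mathbb E\log\Big\langle\sum_{\varepsilon_1,\varepsilon_2\in\{\pm1\}^n}e^{\varepsilon_1\cdot Y_1+\varepsilon_2\cdot Y_2}\Big\rangle\to2\Phi(0,h),\qquad\mathbb E\log\langle e^\Theta\rangle\to\int\big(\vartheta(S)-\vartheta(Q(t))\big)\zeta(dt).$$

Now sample $k$ replicas from the measure proportional to $\hat\nu_N(\boldsymbol\sigma)e^{\varepsilon_1\cdot Y_1(\boldsymbol\sigma)+\varepsilon_2\cdot Y_2(\boldsymbol\sigma)}$. In the limit, their overlap array has the same law as before. Given that array, the two collections $(\varepsilon_i^\ell,Y_i(\boldsymbol\sigma^\ell))_{\ell\le k}$, $i=1,2$, are independent with law $\Pi_T$.

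For finitely supported $\zeta$, these statements are the cascade recursion and the Bolthausen–Sznitman invariance [6], [15, Chapters 2 and 4]. Reweighting preserves the law of the cascade and tilts the Gaussian increments by (5), independently of the new weights. The tilt factorizes over $i=1,2$.

For general $\zeta$, all the quantities involved are uniformly approximable by expectations of continuous functions of finitely many overlaps, by truncation and polynomial approximation as in [15, Theorem 1.3]. One then discretizes $T$ monotonically within $\mathcal T$ and uses the continuity of $\Phi$ and $\Pi_T$. The branching-diffusion formulation appears in [4].

## 3. Log-concavity on events of subexponential probability

Let $\mathbb P_N$ be the joint law of the disorder and of a sample $\boldsymbol\sigma$ from $\mathbf G_N=\bigotimes_aG^a_N$. Define the local fields

$$D^a_i(\sigma)=\tfrac12\big(H^a_N(\sigma^{i\to+})-H^a_N(\sigma^{i\to-})\big),$$

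where $\sigma^{i\to\pm}$ is $\sigma$ with its $i$th spin set to $\pm1$. Let $\mathcal L_N$ be the empirical law, over the sites $i\le N$, of $(\sigma^a_i,D^a_i(\sigma^a))_{a\le n}$.

Call a matrix $S$ *attainable* if, for every neighborhood $U$ of $S$,

$$\limsup_N N^{-1}\log\mathbb P_N\big(R(\boldsymbol\sigma,\boldsymbol\sigma)\in U\big)=0 .$$

Define attainable laws on $\{\pm1\}^n\times\mathbb R^n$ in the same way, using $\mathcal L_N$ and the weak topology. A marginal of an attainable law is attainable for the corresponding subfamily.

By compactness, a closed set of matrices with no attainable point has probability at most $Ke^{-N/K}$. To prove Theorems 1 and 2, it therefore suffices to describe the attainable matrices.

**Proposition 4.** *Let $(\varepsilon,X)$ have an attainable law $\pi$, and let $\Gamma=\xi'(\mathbb E\varepsilon\varepsilon^T)$. For each $e$ with $\pi(\varepsilon=e)>0$, the function*

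$$w\mapsto\log\mathbb E[e^{w\cdot X}\mid\varepsilon=e]-\tfrac12w^T\Gamma w$$

*is finite and concave on $\mathbb R^n$.*

*Proof.* Along a subsequence, there are neighborhoods $U_N$ shrinking to $\pi$ with $\mathbb P_N(\mathcal L_N\in U_N)\ge e^{-o(N)}$. So there are deterministic configurations $\boldsymbol\sigma_N$ such that

$$\mathbb P_N(\mathcal L_N\in U_N\mid\boldsymbol\sigma=\boldsymbol\sigma_N)\ge e^{-o(N)}.\tag{9}$$

In particular, $R(\boldsymbol\sigma_N,\boldsymbol\sigma_N)\to\mathbb E\varepsilon\varepsilon^T$.

For fixed $N$, write the Hamiltonians as affine functions of a finite-dimensional standard Gaussian vector $W$. Given $\boldsymbol\sigma=\boldsymbol\sigma_N$, the density of $W$ with respect to the Gaussian measure is

$$\rho(W)\propto\exp\sum_a\big(H^a_N(\sigma^a_N)-\log Z^a_N\big),$$

which is log-concave. Under this conditional law, an $L$-Lipschitz function of $W$ therefore deviates from its mean by more than $t$ with probability at most $2e^{-t^2/2L^2}$ [13].

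Put $D_i=(D^a_i(\sigma^a_N))_a$. Under the unconditioned Gaussian law, Taylor's formula gives

$$\operatorname{Cov}(D_i,D_j)=\mathbf 1_{i=j}\,\xi'(R(\boldsymbol\sigma_N,\boldsymbol\sigma_N))+O(1/N).$$

Indeed, the entries are $N$ times first differences of $\xi_{ab}$ when $i=j$, and $N$ times second differences otherwise. So the linear part of $W\mapsto(D_i)_{i\le N}$ has bounded operator norm. For bounded Lipschitz $f$, the function $\int f\,d\mathcal L_N$ is then $O(N^{-1/2})$-Lipschitz in $W$, and it concentrates at an exponential rate in $N$. Comparing with (9), the conditional mean of $\mathcal L_N$ converges to $\pi$.

By permutation symmetry, the conditional law of $D_i$ is the same at all sites where $\boldsymbol\sigma_N$ has spin vector $e$. This law therefore converges to $\pi(X\in\cdot\mid\varepsilon=e)$. It is uniformly sub-Gaussian about its mean, so its Laplace transform converges too.

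Writing $D_i=h+LW$, that Laplace transform is

$$\mathbb E[e^{w\cdot D_i}\rho(W)]=e^{w\cdot h+|L^Tw|^2/2}\;\mathbb E\rho(W+L^Tw),$$

with $W$ standard Gaussian. The last factor is log-concave in $w$ by Prékopa's theorem [21], and $LL^T\to\Gamma$. ∎

## 4. Every attainable matrix comes from a diffusion

**Proposition 5.** *Let $S$ be attainable. There is a pair $(\zeta,Q)$ as in (T2), with $Q(1)=S$, whose diffusion has the following properties.*

1. *$Q(t)=\mathbb EM_tM_t^T$ for $t\in\mathcal T$, and $S_{ab}=\mathbb EM^a_1M^b_1$ for $a\ne b$.*
2. *For all $s\in\mathcal T$ and $k\ge1$, the law $\Pi_{k,s}$ is attainable for the family in which each system is repeated $k$ times.*
3. *With $P=\sum_a\mathcal P_a(\mu_a)$,*

$$\Phi(0,h)-\tfrac12\int\big(\vartheta(S)-\vartheta(Q(t))\big)\zeta(dt)\le P.$$

*Proof.* **Step 1: a tilted measure.** Let $|\cdot|$ be the Frobenius norm, and put

$$c_N=-\mathbb E\log\big\langle e^{-N|R(\boldsymbol\sigma,\boldsymbol\sigma)-S|^2}\big\rangle_{\mathbf G_N}\ge0 .$$

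Then $\liminf c_N/N=0$. Otherwise, Gaussian concentration of the logarithm would make $\mathbb E\langle e^{-N|R-S|^2}\rangle$ exponentially small, contradicting attainability.

Let $V_{N,j}$ be independent centered Gaussian fields with covariances $\kappa_j(R)$, independent of the disorder. For $y\in[1,2]^{\mathbb N}$, put $V_N=N^{1/3}\sum_j2^{-j}y_jV_{N,j}$. Let $\nu_N$ be the Gibbs measure on $\Sigma_N^n$ with Hamiltonian

$$\sum_aH^a_N(\sigma^a)-N|R(\boldsymbol\sigma,\boldsymbol\sigma)-S|^2+V_N(\boldsymbol\sigma),$$

and let $F_N(y)$ be its expected log-partition function. By (T1), uniformly in $y$,

$$F_N(y)=\sum_a\mathbb E\log Z^a_N-c_N+O(N^{2/3}).\tag{10}$$

Adding a site changes all means and covariances by $O(1)$. Hence $c_N$ and $F_N(y)$ have uniformly bounded increments in $N$.

Gaussian integration by parts gives $\mathbb E\langle V_N\rangle_{\nu_N}=O(N^{2/3})$. Computing the relative entropy from its definition, we get

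$$\mathbb E\,\mathrm{KL}(\nu_N\,|\,\mathbf G_N)+N\,\mathbb E\big\langle|R(\boldsymbol\sigma,\boldsymbol\sigma)-S|^2\big\rangle_{\nu_N}=c_N+O(N^{2/3}).\tag{11}$$

**Step 2: choice of $N$.** Take $N_j\to\infty$ with $c_{N_j}=o(N_j)$. By the Parisi formula, we can choose integers $m_j$ with

$$c_{N_j}+N_j^{2/3}+\max_{N\le2N_j}\Big|\sum_a\mathbb E\log Z^a_N-NP\Big|\ll m_j\ll N_j .$$

Since $c_N\ge0$, (10) gives $F_{N_j+2m_j}(y)-F_{N_j}(y)\le m_j(2P+o(1))$.

Let $\mathbb E_y$ denote the average over independent uniform coordinates of $y$. Telescoping, and using the bounded increments of $c_N$, we find a sequence of sizes $N$ along which

$$c_N+c_{N+2}=o(N),\qquad\mathbb E_y[F_{N+2}(y)-F_N(y)]\le2P+o(1).\tag{12}$$

We work along this sequence. By (11), the self-overlap tends to $S$ under $\nu_N$ and $\nu_{N+2}$, uniformly in $y$.

**Step 3: the cavity system.** Sort the couplings by the parities of the numbers of occurrences of the indices $N+1$ and $N+2$. This gives

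$$H^a_{N+2}(\sigma,\varepsilon_1,\varepsilon_2)=\hat H^a(\sigma)+\varepsilon_1Y_1^a(\sigma)+\varepsilon_2Y^a_2(\sigma)+\varepsilon_1\varepsilon_2J^a(\sigma).$$

The four Gaussian fields are independent, and $Y^a_i$ has mean $h_a$. By Taylor's formula, their covariances are, up to $O(1/N)$,

$$N\xi_{ab}(R)-2\theta_{ab}(R),\qquad\xi'_{ab}(R),\qquad\xi'_{ab}(R),\qquad0 .$$

Define $\hat\nu_N$ like $\nu_N$, with $\hat H^a$ in place of $H^a_N$. The covariances differ by $O(1)$. By (T1), the self-overlap therefore tends to $S$ under $\hat\nu_N$ as well.

The standard convexity argument [15, §3.2], with free-energy fluctuations $O(\sqrt N)$, gives for each $j$

$$\mathbb E_y\mathbb E\big\langle|V_{N,j}-\mathbb E\langle V_{N,j}\rangle|\big\rangle_{\hat\nu_N}=O(N^{1/4}).$$

Gaussian integration by parts then yields (8) with two errors. The first is $O(N^{1/4-1/3})$ in $L^1(dy)$. The second is the self-overlap term $\mathbb E\langle f\kappa_j(R^{11})\rangle-\mathbb E\langle f\rangle\mathbb E\langle\kappa_j(R^{11})\rangle$, which tends to $0$.

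It suffices to consider countably many $f$, so we can combine the absolute errors in one weighted sum. This sum is $o(1)$ on a set of $y$ of probability $1-o(1)$. Since $F_{N+2}-F_N$ is bounded, (12) lets us choose $y=y_N$ in that set with

$$F_{N+2}(y)-F_N(y)\le2P+o(1).$$

Pass to a subsequence along which the overlap array under $\hat\nu_N$ converges. Then (T2) provides $(\zeta,Q)$.

**Step 4: restoring two sites.** We simplify $\nu_{N+2}$ in three ways. Each changes the free energy, and the averages of bounded Lipschitz observables, by $o(1)$.

- Replace the penalty on $N+2$ sites by the penalty on the first $N$ sites. The difference is $O(|R-S|+1/N)$, which is bounded and tends to zero in probability.
- In the observables, replace the local fields $Y_1^a+\varepsilon^a_2J^a$ and $Y_2^a+\varepsilon^a_1J^a$ at the last two sites by $Y_1^a$ and $Y_2^a$. Integration by parts gives $\mathbb E\langle(J^a)^2\rangle=O(1/N)$.
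- Drop $J$ from the Hamiltonian and replace $V_{N+2}$ by $V_N$. The covariance changes by $O(N^{-1/3})$, so (T1) applies conditionally on $Y_1,Y_2$.

The result is the reweighting of $\hat\nu_N$ in (T3). Likewise, by (T1), replacing $\sum_aH^a_N$ by $\sum_a\hat H^a+\Theta$ changes $F_N(y)$ by $o(1)$. Hence

$$F_{N+2}(y)-F_N(y)\to2\Phi(0,h)-\int\big(\vartheta(S)-\vartheta(Q(t))\big)\zeta(dt),$$

which proves property 3.

**Step 5: the empirical law.** Sample $k$ replicas from $\nu_{N+2}$, and let $\mathcal L$ be their joint empirical law of spins and local fields. For bounded Lipschitz $f$, let $f_i$ be its value at site $i$. Let $g$ be a bounded continuous extension of $T\mapsto\int f\,d\Pi_T$ to all arrays. Symmetry between sites, Step 4 and (T3) give

$$\mathbb E\Big\langle\Big(\int f\,d\mathcal L-g(T)\Big)^2\Big\rangle=\mathbb E\big\langle(f_{N+1}-g(T))(f_{N+2}-g(T))\big\rangle+O(1/N)\to0 .$$

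Thus $(T,\mathcal L)$ converges in law to $(T,\Pi_T)$. Overlaps are second moments of the spins under $\mathcal L$. This proves property 1, first for $\zeta$-almost every $t$ and then on $\mathcal T$ by continuity.

Finally, let $U$ be an open neighborhood of $\Pi_{k,s}$, where $s\in\mathcal T$. By the support statement in (T2), the event $\{\mathcal L\in U\}$ has probability at least some $c>0$ under $\mathbb E\nu_{N+2}^{\otimes k}$ for large $N$. By the entropy inequality, its probability under $\mathbb E\mathbf G_{N+2}^{\otimes k}$ is at least

$$\exp\Big(-\frac{k\,\mathbb E\,\mathrm{KL}(\nu_{N+2}\,|\,\mathbf G_{N+2})+\log2}{c}\Big).$$

This is $e^{-o(N)}$ by (11) and (12), which proves property 2. ∎

From now on, fix an attainable $S$ and the diffusion of Proposition 5. Property 1 implies that $1\notin\mathcal T$ and that $|S_{ab}|<1$ for $a\ne b$. Let $t_0=\min\mathcal T$.

## 5. Rigidity of the diffusion

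### 5.1 The concavity constraint

**Lemma 6.** *Let $s\in\mathcal T$, $a\le n$ and $z\in h+\operatorname{Ran}A(s)$. Put $d=A_{aa}(1)-A_{aa}(s)$. Then*

$$\lambda\mapsto\log\mathbb E_{s,z}\frac{e^{\lambda X^a_1}}{\cosh X^a_1}-\frac{d\lambda^2}2$$

*is concave.*

*Proof.* Take copies $(\varepsilon^\ell,X^\ell)_{\ell\ge0}$ that agree until time $s$ and are conditionally independent afterwards. Apply Proposition 4 to the attainable law formed by coordinate $a$ of copy $0$ and all coordinates of copies $1,\dots,k$.

Use the linear form $X^{0,a}_1-\bar X_k$, where $\bar X_k=k^{-1}\sum_{\ell=1}^kX^{\ell,a}_1$. Since $\mathbb E\varepsilon^\ell_a\varepsilon^{\ell'}_a=Q_{aa}(s)$ for $\ell\ne\ell'$, the corresponding value of $w^T\Gamma w$ is $(1+1/k)d$. With $\mathcal G_k=\sigma(\varepsilon^1,\dots,\varepsilon^k)$, it follows that

$$e^{-(1+1/k)d\lambda^2/2}\;\mathbb E\Big[e^{\lambda(X^{0,a}_1-\bar X_k)}\mathbf 1\{\varepsilon^0_a=1\}\,\Big|\,\mathcal G_k\Big]$$

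is almost surely log-concave in $\lambda$.

As $k\to\infty$, $\bar X_k\to m(X_s):=\mathbb E_{s,X_s}X^a_1$, with uniformly bounded exponential moments. Also $k^{-1}\sum_{\ell=1}^k\varepsilon^\ell\to\nabla\Phi(s,X_s)$, and $\nabla\Phi(s,\cdot)$ is injective by (6). So $X_s$ is $\mathcal G_\infty$-measurable. Given $X_s$, the pair $(\varepsilon^0,X_1^0)$ is independent of $\mathcal G_\infty$.

By martingale convergence, the displayed quantity converges in $L^1$ to

$$e^{-d\lambda^2/2-\lambda m(X_s)}\;\mathbb E_{s,X_s}\frac{e^{(\lambda+1)X^a_1}}{2\cosh X_1^a}.$$

This proves the claim for almost every value of $X_s$. Continuity in $z$ extends it to the support. ∎

We use Lemma 6 in the following form. Write $z=h+v$ with $v\in\operatorname{Ran}A(s)$, and set

$$Z_t=z+B_t-B_s,\qquad u_t=\operatorname{Cov}(Z_t,Z_1^a)=(A(t)-A(s))e_a .$$

Suppose that, up to a factor independent of $\lambda$,

$$\mathbb E_{s,z}\big[e^{\lambda X^a_1}/\cosh X^a_1\big]\propto\mathbb E\exp\big(\lambda Z^a_1+\Psi(Z)\big).\tag{13}$$

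Here $\Psi(Z)$ will be a signed integral over $t$ of functions of $Z_t$ with bounded first and second derivatives.

By the Cameron–Martin formula and Lemma 6, $\log\mathbb Ee^{\Psi(Z+\lambda u)}$ is concave in $\lambda$. Let $\tilde{\mathbb E}$ denote expectation tilted by $e^{\Psi(Z+\lambda u)}$. Differentiating twice and dropping the nonnegative variance term gives

$$\tilde{\mathbb E}\big[\partial_\lambda^2\Psi(Z+\lambda u)\big]\le0.\tag{14}$$

The functional $\Psi$ is Lipschitz in the supremum norm. So the density of the tilt lies between $K^{-1}e^{-K\|Z-z\|_\infty}$ and $Ke^{K\|Z-z\|_\infty}$. Consequently, for each coordinate $c$,

$$\tilde{\mathbb E}\,e^{-2|Z^c_t+\lambda u^c_t|}\asymp e^{-2|v_c+\lambda u^c_t|}.\tag{15}$$

The constants depend only on $A$, $h$ and the Lipschitz constant of $\Psi$.

### 5.2 Proportional coordinates coincide up to sign

**Lemma 7.** *Let $t\in\mathcal T\cup\{1\}$ and $a\ne b$, and suppose $A_{ab}(t)^2=A_{aa}(t)A_{bb}(t)>0$. Then $t<1$, and for some sign $\varsigma$, almost surely,*

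$$M^b_t=\varsigma M^a_t,\qquad B^b_t=\varsigma B^a_t,\qquad g^b_{i_1\dots i_p}=\varsigma^pg^a_{i_1\dots i_p}\ \text{ for all }p .$$

*Proof.* By (1), $Q_{ab}(t)^2=Q_{aa}(t)Q_{bb}(t)>0$. This excludes $t=1$, since $|S_{ab}|<1$. By property 1, $M^b_t$ is a constant multiple of $M^a_t$.

The variables $X^a_t$ and $X^b_t$ are unbounded. By (6), both $|M^a_t|$ and $|M^b_t|$ have essential supremum 1, so the multiple is a sign $\varsigma$. By (6) again, $X^b_t-\varsigma X^a_t$ is bounded. The drift in (3) is bounded, so the centered Gaussian variable $B^b_t-\varsigma B^a_t$ is bounded, and hence zero.

Finally, with $q=Q_{aa}(t)=Q_{bb}(t)=\varsigma Q_{ab}(t)>0$,

$$0=\mathbb E(B^b_t-\varsigma B^a_t)^2=\sum_pp\,q^{p-1}\,\mathbb E\big(g^b_{i_1\dots i_p}-\varsigma^pg^a_{i_1\dots i_p}\big)^2 .$$

Every term must vanish. ∎

Define the *separation times*

$$\tau_{ab}=\max\{t\in[0,1]:\ B^b_t=B^a_t\text{ a.s., or }B^b_t=-B^a_t\text{ a.s.}\}.$$

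For each sign $\varsigma$, the function $\mathbb E(B^b_t-\varsigma B^a_t)^2$ is nondecreasing and is affine on gaps. It follows that $\tau_{ab}\in\mathcal T\cup\{0,1\}$, and that $B^b=\varsigma_{ab}B^a$ on $[0,\tau_{ab}]$ for some sign $\varsigma_{ab}$. Hence

$$\tau_{ab}\ge\min(\tau_{ac},\tau_{bc}).\tag{16}$$

We have $\tau_{aa}=1$, and Lemma 7 gives $\tau_{ab}<1$ for $a\ne b$.

### 5.3 Separated coordinates are independent

**Proposition 8.** *For all $a\ne b$, the function $A_{ab}$ is constant on $[\tau_{ab}\vee t_0,1]$.*

*Proof.* Call $r\in[t_0,1]$ *good* if $A_{ab}$ is constant on $[\tau_{ab}\vee r,1]$ for all $a\ne b$. The good times form a closed interval containing 1. Let $r$ be its minimum, and suppose for a contradiction that $r>t_0$. Then $x(r-)=\zeta([0,r))>0$.

**The main inequality.** Fix $s\in\mathcal T$ with $s<r$, and fix $a$. Let $I=\{c:\tau_{ac}\ge r\}$. By (16) and the goodness of $r$, the matrix $\dot A$ is block diagonal on $[r,1]$, with blocks $I$ and $I^c$. On that interval $\Phi=\Phi_I+\Phi_{I^c}$, where each term depends only on its own block, and the blocks evolve independently.

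Apply (5) to all coordinates on $[s,r]$, and to the block $I$ on $[r,1]$. Since $x(1-)=1$, we obtain (13) with

$$\begin{aligned}\Psi(Z)={}&x(r-)\Phi_{I^c}(r,Z_r)+\sum_{c\in I\setminus\{a\}}\log\cosh Z^c_1\\&-\int_{(s,r)}\Phi(t,Z_t)\,\zeta(dt)-\int_{[r,1)}\Phi_I(t,Z_t)\,\zeta(dt).\end{aligned}$$

The Lipschitz constant of $\Psi$ is bounded independently of $s$.

Take $\lambda\ge0$ and $v\in\operatorname{Ran}A(s)$ with $v_a\ge0$. For $c\in I$ we have $v_c=\varsigma_{ac}v_a$. Because $r$ is good, we also have $u^c_t=\varsigma_{ac}u^a_{t\wedge\tau_{ac}}$. Therefore

$$|v_c+\lambda u^c_t|\ge v_a+\lambda u^a_{t\wedge r}\qquad(c\in I,\ t\ge s).$$

Now use (14), and estimate each term by (6) and (15). Keep one coordinate $b\notin I$ from the first term of $\Psi$, and discard the second term, which is convex. This gives

$$x(r-)\,(u^b_r)^2e^{-2|v_b+\lambda u^b_r|}\le K\int_{(s,r)}\Big(\sum_{c\notin I}(u^c_t)^2+e^{-2v_a}\Big)\zeta(dt)+Ke^{-2(v_a+\lambda u^a_r)},\tag{17}$$

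where $K$ does not depend on $s$, $v$ or $\lambda$.

**Case 1: $s:=\sup(\mathcal T\cap[0,r))<r$.** Then $\zeta((s,r))=0$ and $A$ is affine on $[s,r]$. Put $\Delta=A(r)-A(s)$. Since $s$ is not good, there are $a,b$ with $\tau_{ab}<r$ and $\Delta_{ab}\ne0$.

Replace $(v,\lambda)$ by $(Lv,L\lambda)$ in (17) and let $L\to\infty$. We get

$$|v_b+\lambda\Delta_{ab}|\ge v_a+\lambda\Delta_{aa}\qquad\text{for all }\lambda\ge0\text{ and }v\in\operatorname{Ran}A(s)\text{ with }v_a\ge0.\tag{18}$$

The same holds with $a$ and $b$ exchanged.

Taking $v=0$ gives $|\Delta_{ab}|\ge\max(\Delta_{aa},\Delta_{bb})$. Since $\Delta$ is positive semidefinite, $\Delta_{aa}=\Delta_{bb}=\varsigma\Delta_{ab}$ for a sign $\varsigma$.

Taking $\lambda$ large in (18) now gives $\varsigma v_b\ge v_a$ whenever $v_a\ge0$. The exchanged inequality, applied to $\varsigma v$, then gives $v_a\ge\varsigma v_b$. Replacing $v$ by $-v$ if necessary, we conclude that $v_b=\varsigma v_a$ on all of $\operatorname{Ran}A(s)$.

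Thus both $B_s$ and $B_r-B_s$ have $b$-coordinate equal to $\varsigma$ times their $a$-coordinate. So $B^b_r=\varsigma B^a_r$, contradicting $\tau_{ab}<r$.

**Case 2: $\mathcal T$ accumulates at $r$ from the left.** Take $s_0\in\mathcal T\cap[0,r)$ larger than all the separation times that are less than $r$. Put

$$\omega(t)=\max_{a,b:\ \tau_{ab}<r}|A_{ab}(r)-A_{ab}(t)| .$$

Since $s_0$ is not good, $\omega$ has a positive maximum on $[s_0,r]$. It is convex on each gap and vanishes at $r$, so this maximum is attained at some $s\in\mathcal T\cap[s_0,r)$. Let the pair $a,b$ realize $\omega(s)$.

Since $s>\tau_{ab}$, Lemma 7 shows that the $\{a,b\}$ block of $A(s)$ is either invertible or has exactly one zero diagonal entry. After exchanging $a$ and $b$ if necessary, there is therefore $v\in\operatorname{Ran}A(s)$ with $v_a=1$ and $v_b=0$.

By the choice of $s$, we have $|u^b_r|=\omega(s)$, and $|u^c_t|\le2\omega(s)$ for $c\notin I$ and $t\in[s,r]$. Apply (17) to $Lv$ with $\lambda=0$, let $L\to\infty$, and divide by $\omega(s)^2$. This gives

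$$x(r-)\le4nK\,\zeta((s_0,r)).$$

The right side tends to zero as $s_0\uparrow r$, a contradiction. ∎

## 6. Identification of the diffusion and proofs of the theorems

Proposition 8 does not control the overlaps at time $t_0$. To determine them, we show that each coordinate is the Parisi diffusion of its own system.

### 6.1 Reduction to scalar diffusions

Define

$$\gamma_a(t)=x(t)\big(1+\#\{b\ne a:\tau_{ab}>t\}\big),\qquad q_a(t)=(\xi'_{aa})^{-1}(A_{aa}(t)).$$

The function $q_a$ is continuous and nondecreasing from $[0,1]$ onto $[0,1]$. It equals $Q_{aa}$ on $\mathcal T$.

By Proposition 8, $\dot A_{ab}=\varsigma_{ab}\dot A_{aa}\mathbf 1\{t<\tau_{ab}\}$ for almost every $t>t_0$, while $x=0$ before $t_0$. If $A_{aa}(\tau_{ab})>0$, then Lemma 7 and the martingale property give $M^b=\varsigma_{ab}M^a$ on $[0,\tau_{ab}]$. Otherwise $\dot A_{aa}=0$ on that interval. In either case,

$$x\,(\dot AM)_a=\gamma_a\dot A_{aa}M^a .\tag{19}$$

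Let $\varphi_a$ solve (2) with $n=1$ and data $(A_{aa},\gamma_a)$, and let primes denote spatial derivatives. By (19) and Itô's formula, the bounded process $E_t=\varphi_a'(t,X^a_t)-M^a_t$ has drift $-\gamma_a\dot A_{aa}\varphi_a''E_t$. Also $E_1=0$. Hence $\mathbb E|E_t|\le K\int_t^1\mathbb E|E_{t'}|\,dt'$, and Gronwall's inequality gives

$$M^a_t=\varphi_a'(t,X^a_t).\tag{20}$$

So $X^a$ is the scalar diffusion with data $(A_{aa},\gamma_a)$, and $dM^a=\varphi_a''\,dB^a$. We record three consequences for $a\ne b$.

**(i)** By Proposition 8, $\mathbb EM^a_tM^b_t$ is constant after $\tau_{ab}\vee t_0$. Thus $S_{ab}=Q_{ab}(t)$ for all $t\in\mathcal T$ with $t\ge\tau_{ab}$. This includes $t=\tau_{ab}\vee t_0$.

**(ii)** For $t\in\mathcal T$ with $t\le\tau_{ab}$,

$$q_a(t)=q_b(t)=\varsigma_{ab}Q_{ab}(t),\qquad\theta_{ab}(Q_{ab}(t))=\theta_{aa}(q_a(t)).$$

This follows from Lemma 7 if $A_{aa}(t)>0$. Otherwise all the terms vanish.

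**(iii)** If $A_{aa}(\tau_{ab})>0$, then $a$ and $b$ are twins with sign $\varsigma=\varsigma_{ab}$. Lemma 7 gives the relation between the couplings. For the fields, put $\tau=\tau_{ab}$. We have $X^b_\tau-h_b=\varsigma(X^a_\tau-h_a)$, and $X^a_\tau$ has full support. By (20),

$$\varphi_b'(\tau,h_b+\varsigma y)=\varsigma\,\varphi_a'(\tau,h_a+y)\quad\text{for all }y\in\mathbb R.$$

Both $\varphi_a'(\tau,\cdot)$ and $\varphi_b'(\tau,\cdot)$ are odd and strictly increasing. Taking $y=-h_a$ gives $h_b=\varsigma h_a$.

### 6.2 The scalar order parameters are the Parisi measures

Let $m_a$ be the image under $q_a$ of the signed measure $d\gamma_a$ on $[0,1]$, with the convention $\gamma_a(0-)=0$. It has total mass 1 and is carried by $q_a(\mathcal T)$. Its negative part consists of finitely many atoms.

Each value $m_a([0,q])$ is a value of $\gamma_a$. It is zero for $q<q_a(t_0)$, nonnegative for $q=q_a(t_0)$, and positive for $q>q_a(t_0)$.

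**Proposition 9.** *For all $a$, $m_a=\mu_a$ and $q_a(t_0)=\underline q_a$. For all $a\ne b$, $Q_{ab}(t_0)=\chi_{ab}$.*

*Proof.* **Step 1: $m_a$ is a probability measure.** Suppose it has a negative atom at $q_*$. Then $q_*>q_a(t_0)$. Take $s\in\mathcal T$ with $q_a(s)<q_*$.

By (5) for the scalar diffusion, (13) holds with

$$\Psi(Z)=-\int_{(s,1)}\varphi_a(t,Z^a_t)\,d\gamma_a(t).$$

So (14) says that

$$\int_{(s,1)}(u^a_t)^2\,\tilde{\mathbb E}\,\varphi_a''(t,Z^a_t+\lambda u^a_t)\,d\gamma_a(t)\ge0 .$$

The integrand depends on $t$ only through $q_a(t)$, and it vanishes when $q_a(t)=q_a(s)$. Put $u(q)=\xi'_{aa}(q)-A_{aa}(s)$. By (6) and (15),

$$e^{-2|v+\lambda u(q_*)|}\le K\int_{(q_a(s),1]}e^{-2|v+\lambda u(q)|}\,m_a^+(dq),\tag{21}$$

with $K$ independent of $v$ and $\lambda$. Here $\lambda$ is any real number. The number $v$ is arbitrary if $q_a(s)>0$, and $v=0$ otherwise. The positive part $m_a^+$ has no atom at $q_*$.

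If $s$ can be chosen with $q_a(s)>0$, take $v=-\lambda u(q_*)$ and let $\lambda\to\infty$. The left side of (21) equals 1 and the right side tends to 0, a contradiction.

Otherwise $q_a(t_0)=0$ and $m_a^+((0,q_*])=0$. Take $s=t_0$ and $v=0$, multiply (21) by $e^{2\lambda u(q_*)}$, and let $\lambda\to\infty$. We get the same contradiction.

**Step 2: the free energy splits.** We have $\gamma_a(t)=m_a([0,q_a(t)])$ for $dA_{aa}$-almost every $t$. A time change therefore gives $\varphi_a(t,\cdot)=\phi_{a,m_a}(q_a(t),\cdot)$. Applying (4) to $\Phi$ and to each $\varphi_a$, and using (19), we get

$$\Phi(0,h)=\sum_a\phi_{a,m_a}(0,h_a).$$

By (i) and (ii), for $t\in\mathcal T$,

$$\theta_{ab}(S_{ab})-\theta_{ab}(Q_{ab}(t))=\theta_{aa}(q_a(\tau_{ab}))-\theta_{aa}(q_a(t\wedge\tau_{ab})).$$

This also holds for $b=a$. The $\zeta$-integral of the right side is $\int_0^{\tau_{ab}}x\,d(\theta_{aa}\circ q_a)$. Summing over $b$ gives

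$$\int_0^1\gamma_a\,d(\theta_{aa}\circ q_a)=\int(\theta_{aa}(1)-\theta_{aa}(q))\,m_a(dq).$$

Property 3 of Proposition 5 now reads $\sum_a\mathcal P_a(m_a)\le\sum_a\mathcal P_a(\mu_a)$. Each $\mu_a$ is the unique minimizer of $\mathcal P_a$, so $m_a=\mu_a$. In particular, $q_a(t_0)=\min\operatorname{supp}m_a=\underline q_a$.

**Step 3: the overlaps at $t_0$.** There is no drift before $t_0$. By (20), $M^a_{t_0}=f_a(B^a_{t_0})$, and $B_{t_0}$ has covariance $\xi'(Q(t_0))$. Property 1 then says that $Q_{ab}(t_0)$ is a fixed point of the map in Lemma 3. Hence it equals $\chi_{ab}$. ∎

### 6.3 Proof of Theorem 1

Let $n=2$ and let $S$ be attainable. The systems are not twins, so (iii) gives $A_{11}(\tau_{12})=0$.

If $\tau_{12}\le t_0$, then $S_{12}=Q_{12}(t_0)$ by (i). If $\tau_{12}>t_0$, then (i) and (ii) give $S_{12}=Q_{12}(\tau_{12})=0=Q_{12}(t_0)$. In both cases $S_{12}=\chi_{12}$ by Proposition 9.

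So the closed set $\{|S_{12}-\chi_{12}|\ge\delta\}$ contains no attainable matrix, and its probability is at most $Ke^{-N/K}$. ∎

### 6.4 Proof of Theorem 2

Take three identical systems, and let $S$ be attainable. By Proposition 9 and Lemma 3, all entries of $Q(t_0)$ equal $\underline q$. Hence $\tau_{ab}\ge t_0$ for all $a,b$. By (i) and (ii),

$$S_{ab}=\varsigma_{ab}\,q_a(\tau_{ab})=\varsigma_{ab}\,q_b(\tau_{ab}),\qquad|S_{ab}|\ge\underline q .$$

Let $\tau=\min(\tau_{13},\tau_{23})$. By (16), $\tau_{12}\ge\tau$, so

$$|S_{12}|=q_1(\tau_{12})\ge q_1(\tau)=q_3(\tau)=\min(|S_{13}|,|S_{23}|).$$

If all three overlaps are nonzero, then $B^1_\tau,B^2_\tau,B^3_\tau$ have positive variance and agree up to the signs $\varsigma_{ab}$. These three signs therefore have product 1. So $S_{12}S_{13}S_{23}\ge0$ in all cases.

Finally, if some $S_{ab}<0$, then by (iii) the system is its own twin with sign $-1$, which means that it is symmetric. For a system that is not symmetric, the absolute values above can therefore be removed.

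The closed events in Theorem 2 thus contain no attainable matrix, and their probabilities are at most $Ke^{-N/K}$. ∎
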